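\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\vv}{\mathsf v}
\newcommand{\NN}{\mathsf N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\allowdisplaybreaks

\begin{document}

\title{Anomalous dissipation from smooth data for the\\ Navier--Stokes equations in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the unforced incompressible Navier--Stokes equations in $\R^d$, $d\ge 20$, and construct a smooth initial velocity that produces anomalous dissipation. The datum has compactly supported vorticity and does not depend on the viscosity, and the solutions are smooth on a common time interval. In the inviscid limit they lose no energy before a certain time $T_*$, and they lose all but an arbitrarily small prescribed fraction of it immediately afterwards. The mechanism is a higher-dimensional form of the eroding vortex behind the optimal vorticity growth in axisymmetric flows without swirl. A Hill vortex is stretched, sheds a thin wake, and carries the energy to arbitrarily small scales in finite time.
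\end{abstract}

\maketitle

\section{Introduction}

The incompressible Navier--Stokes equations in $\R^d$ read
\begin{equation}\label{NS}
\rd_tu+u\cdot\nb u+\nb P=\nu\Delta u,\qquad \nb\cdot u=0,\qquad u(\cdot,0)=u_0,
\end{equation}
and become the Euler equations when $\nu=0$. Smooth solutions satisfy
\[
\|u(t)\|_{L^2}^2+2\nu\int_0^t\|\nb u\|_{L^2}^2\,dt'=\|u_0\|_{L^2}^2 .
\]
Turbulence theory postulates that vortex stretching can move energy to arbitrarily small scales in finite time, so that the second term need not vanish with $\nu$. This is called \emph{anomalous dissipation}.

We work with bi-rotational flows without swirl. Write $d=n+3$ and $\R^d=\R^{n+1}\times\R^2$, and let $r$ and $z$ be the radial variables of the two factors. If $u=u_r(r,z,t)e_r+u_z(r,z,t)e_z$, then $\rd_r(r^nzu_r)+\rd_z(r^nzu_z)=0$, and the scalar vorticity $\omega=\rd_ru_z-\rd_zu_r$ solves
\begin{equation}\label{vort}
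\rd_t\omega+\rd_r(u_r\omega)+\rd_z(u_z\omega)
=\nu\,\rd_r\big(r^{-n}\rd_r(r^n\omega)\big)+\nu\,\rd_z\big(z^{-1}\rd_z(z\omega)\big)
\end{equation}
in the quadrant $\Pi^+=\{r>0,\ z>0\}$. For $\nu=0$ the relative vorticity
\[
\xi=\frac{\omega}{r^nz}
\]
is transported, so vorticity is amplified when it moves towards large $r$. We first recall the work that leads to our result.

\medskip\noindent\textbf{Vorticity growth in three dimensions.}
For axisymmetric Euler flows without swirl in $\R^3$, Childress \cite{Ch} predicted that the fastest growth of the vorticity is $t^{4/3}$. Childress--Gilbert--Valiant \cite{CGV} described a mechanism for it: a pair of anti-parallel rings expands, keeps its energy, and continually loses volume to a thin wake. The upper bound was proved by Lim--Jeong \cite{LJ}, and for other classes of data in \cite{SWZ,EY}. Lower bounds for general anti-parallel data are due to Choi--Jeong \cite{CJ}, Gustafson--Miller--Tsai \cite{GMT}, Egamberganov--Yao \cite{EY} and Cao--Fan--Qin (see the accounts in \cite{Eg,PJMW}). Recently del Pino--Juneman--Musso--Wei \cite{PJMW} constructed an eroding vortex patch that attains the rate $t^{4/3}$. In this setting the energy needs infinite time to reach arbitrarily small scales.

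\medskip\noindent\textbf{Higher dimensions.}
Stretching is stronger in higher dimensions, which makes them a natural place to look for singular behavior \cite{DE,GMT}. Bi-rotational flows were proposed for this purpose by Khesin--Yang \cite{KY}; see \cite{EL} for upper bounds on their growth. Blow-up of Euler flows from smooth data has also been announced in $\R^3$; see the account in \cite{Zh}. Blow-up is necessary for anomalous dissipation from smooth data. It does not, however, say whether any energy reaches small scales, or how the viscous solutions behave at and after the singular time.

\medskip\noindent\textbf{Anomalous dissipation.}
For the three-dimensional equations with an external force, anomalous dissipation was established by Bru\`e--De Lellis \cite{BD}; see also \cite{BCCDS,Che,CP}. A boundary-driven example is given in \cite{Bdry}. Jeong--Yoneda \cite{JY} obtained enhanced dissipation by vortex stretching, for data that depend on the viscosity. We refer to \cite{Dr} for a survey.

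\subsection{Our results}
We write $H^\infty=\bigcap_mH^m$.

\medskip\noindent\textbf{Dissipation in the inviscid limit.}
Our main theorem involves no force and no boundary, and concerns a single smooth datum.

\begin{theorem}[Anomalous dissipation from smooth data]\label{thm1}
Let $d\ge20$ and $\delta_0\in(0,1)$. There exist a nonzero divergence-free $u_0\in H^\infty(\R^d)$ with compactly supported vorticity, and times $0<T_*<T_0$, with the following properties. For every $\nu\in(0,1]$, \eqref{NS} has a unique solution $u^\nu\in C([0,T_0];H^\infty)$, and
\begin{align}
\lim_{\nu\to0}\,2\nu\int_0^t\|\nb u^\nu\|_{L^2}^2\,dt'&=0 &&\text{for }0\le t<T_*,\label{before}\\
\liminf_{\nu\to0}\,2\nu\int_0^t\|\nb u^\nu\|_{L^2}^2\,dt'&\ge(1-\delta_0)\|u_0\|_{L^2}^2 &&\text{for }T_*<t\le T_0.\label{after}
\end{align}
The time $T_*$ is the lifespan of the smooth Euler solution with datum $u_0$.
\end{theorem}

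The limits are taken over all viscosities, not along a chosen sequence. We know of no example in the literature, in any dimension, of anomalous dissipation for \eqref{NS} from a fixed smooth and compactly supported vorticity.

\medskip\noindent\textbf{Growth estimates that are uniform in the viscosity.}
The datum is a Hill vortex of size $\ell$ in the three variables $(r,z e_z)$, centered at $r=R\gg\ell$, with $\xi=1$ inside. Its speed is of order $R^n\ell^2$ and its energy is of order $R^{3n}\ell^7$. If it keeps its shape and its energy, then $\ell\approx R^{-3n/7}$ and $R'\approx R^{n/7}$, so $R$ becomes infinite in finite time when $n>7$. The viscous solutions follow this law up to a radius that is a negative power of $\nu$.

\begin{theorem}[Persistence of the eroding vortex]\label{thm2}
Let $n=d-3\ge17$, let $R_0$ be sufficiently large, and let $u_0$ be the datum defined in Section~\ref{sec32}. For all sufficiently small $\nu>0$ there are a time $t_\nu\lesssim R_0^{1-n/7}$ and functions $R,\ell\in C^1([0,t_\nu])$ with $R(0)=R_0$ and
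\[
R'\approx R^{n/7},\qquad \ell\approx R^{-3n/7},\qquad R(t_\nu)\approx\nu^{-\frac{70}{113n+217}},
\]
such that $|\xi-1|\le3\nu$ on $\{(r-R)^2+z^2\le\ell^2/4\}$. In particular $\|\omega(t)\|_{L^\infty}\gtrsim R(t)^{4n/7}$. The implicit constants depend only on $n$.
\end{theorem}

These results do not settle the problem in three dimensions. The bound $d\ge20$ comes from the method, and the scaling above suggests that $d\ge11$ should suffice. The energy is dissipated at distances from the origin that diverge as $\nu\to0$. We do not claim stability under general perturbations of the datum.

\subsection{Overview of the proof strategy}
The volume $R^n\ell^3$ of the vortex tends to zero. Any irrotational fluid that entered its core could therefore come to dominate it, and orbital stability of Hill's vortex \cite{Choi} is not enough. We show that essentially none enters. With $\eps=n\ell/R$, we compute the boundary of the eroding vortex to first order in $\eps$. It ends in a thin tube, through which fluid leaves with flux $\frac8{63}\eps$. As long as the actual boundary is close to this one, particles move \emph{into} a thin layer around it from both sides. The maximum principle then keeps $\xi$ very close to $1$ inside and to $0$ outside.

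It remains to show that perturbations of the boundary are damped. Moffatt--Moore \cite{MM} found that the linearization at Hill's vortex is tridiagonal in Legendre polynomials. We use the moments $A_k$ of the boundary displacement against $\frac12(P_k+P_{k-1})$. For $k\ge3$ the linearized equations are
\[
\frac{dA_k}{d\tau}=c_kA_{k+1}-c_{k-1}A_{k-1}-(c_k-c_{k-1})A_k,\qquad c_2=0,\quad c_k-c_{k-1}\ge\tfrac13 .
\]
This is a skew-symmetric system with strict damping. We combine finitely many $A_k$ with a distance-weighted functional of the kind used for vortex patches \cite{SV}, whose derivative is estimated by symmetrizing the kernel as in \cite{De}. The argument requires no regularity of the actual boundary, so it tolerates viscosity. The closest earlier work is \cite{PJMW}, where an inviscid patch is followed by contour dynamics, and where outflow into the wake also produces decay in a weighted norm.

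We lose track of the vortex at the time $t_\nu$. From then on we use mixed moments of the vorticity. As in \cite{EY}, their derivatives are written as quadratic forms in the velocity; decreasing mixed moments were used in three dimensions by Cao--Fan--Qin. These moments force the energy out to radii at which it can only be stored on scales below the viscous one.

\subsection{Organization of the paper}
Section~\ref{sec2} contains estimates for general flows with $\omega\ge0$. In Section~\ref{sec3} we construct the approximate vortex and set up a bootstrap argument. It is closed in Section~\ref{sec4}, which proves Theorem~\ref{thm2}. Theorem~\ref{thm1} is proved in Section~\ref{sec5}.

\section{Preliminaries}\label{sec2}

\subsection{Notation and conventions}
\begin{itemize}
\item We fix $n\ge17$ and $\alpha=10^{-3}$. Constants, including those in $\lesssim$ and $\approx$, depend only on $n$ unless indicated otherwise.
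\item Integrals $\iint$ with no stated measure are over $\Pi^+$ with respect to $dr\,dz$. We set
\[
\Gamma=\iint\omega,\qquad Z=\iint z^2\omega,\qquad E=\iint|u|^2r^nz,\qquad \cE=\iint\omega^2r^nz .
\]
Thus $E$ is a constant multiple of $\|u\|_{L^2}^2$, and $E'=-2\nu\cE$.
\item A function of $(r,z)$ is also viewed as a function of $X\in\R_+\times\R^4\subset\R^5$, where $r$ is the first coordinate and $z$ is the length of the other four. From now on $\nb$ and $\Delta$ refer to $\R^5$.
\item We put $q=\omega/z$ and $g=\omega/(rz)$. Then $\int q\,dX=2\pi^2Z$ and $\int r^nq^2dX=2\pi^2\cE$.
\end{itemize}

\subsection{The Biot--Savart law}
Let $\Delta_{n+7}=\rd_r^2+\frac{n+2}r\rd_r+\rd_z^2+\frac3z\rd_z$ be the Laplacian of $\R^{n+3}\times\R^4$, and let $\varphi=(-\Delta_{n+7})^{-1}g$. Set $f=r\varphi$ and $\psi=r^nz^2f$. Then
\begin{equation}\label{BS}
u_r=\frac{\rd_z\psi}{r^nz}=r(2\varphi+z\rd_z\varphi),\qquad
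u_z=-\frac{\rd_r\psi}{r^nz}=-z\big((n+1)\varphi+r\rd_r\varphi\big),
\end{equation}
and $E=\iint\psi\omega$. Integrating the Newtonian kernel over $S^{n+2}$ gives, for $q\ge0$ and $j=0,1$,
\begin{equation}\label{ker}
|\nb^j\varphi(X)|\lesssim\int\frac{(r')^{n+1}}{(r+r'+|X-X'|)^{n+2}}\,\frac{q(X')}{|X-X'|^{3+j}}\,dX' .
\end{equation}
In particular,
\begin{equation}\label{ker2}
f\lesssim\int\frac{q\,dX'}{|X-X'|^3},\qquad
|u|\lesssim\int\frac{z+|X-X'|}{|X-X'|^4}\,q\,dX'.
\end{equation}
We call $\omega$ \emph{admissible} if $0\le q\le3(r+r^n)$, $\Gamma\le1$ and $Z\le1$. We denote by $Z_r$ the contribution of $\{r/2<r'<2r\}$ to $Z$. The next lemma is in the spirit of the interpolation inequalities of \cite{FS}.

\begin{lemma}\label{vel}
If $\omega$ is admissible, then
\[
\begin{aligned}
&\textup{(a)}\ \ f+|u|\lesssim1+r^{3n/5}Z_r^{2/5}, &\qquad&\textup{(b)}\ \ \|u\|_{L^\infty}\lesssim1+\cE^{2/5},\\
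&\textup{(c)}\ \ |u_r|\lesssim r+r^n, &&\textup{(d)}\ \ zf\lesssim\log(2+r).
\end{aligned}
\]
\end{lemma}

\begin{proof}
Let $M(\delta)$ be the integral of $q$ over the ball of center $X$ and radius $\delta$. This ball contains a fraction $O(\delta^3(z+\delta)^{-3})$ of each $3$-sphere on which $(r',z')$ is constant. Hence
\[
M(\delta)\lesssim\min\Big\{\delta^5\sup q,\ \frac{\delta^3Z}{(z+\delta)^3},\ \frac{\delta^3\Gamma}{z+\delta}\Big\},
\]
with the supremum taken over the ball. If $\delta\le r/2$, then $Z$ can be replaced by $Z_r$, and the Cauchy--Schwarz inequality also gives $M(\delta)\lesssim\delta^4(z+\delta)^{-3/2}(r^{-n}\cE)^{1/2}$.

By \eqref{ker2}, $f+|u|\lesssim\sum(z+\delta)\delta^{-4}M(\delta)$, summed over dyadic $\delta$. The terms with $\delta\ge\frac12\max(r,1)$ contribute $O(1)$. Put $\varkappa=\delta(z+\delta)$, which grows geometrically with $\delta$. The other terms are bounded by a constant times $\min(\varkappa,\varkappa^{-3/2})$ if $r\le1$, and times
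\[
\min\big\{r^n\varkappa,\ Z_r\varkappa^{-3/2},\ (r^{-n}\cE)^{1/2}\varkappa^{-1/4}\big\}
\]
if $r\ge1$. Summation gives (a), (b), and also (c) for $r\ge1$. For $r\le1$, \eqref{BS} and \eqref{ker} give
\[
\frac{|u_r|}r\lesssim\int\frac{z+|X-X'|}{|X-X'|^4}\,\frac{q\,dX'}{r'+|X-X'|}\lesssim\sum\min(\varkappa,\varkappa^{-2})\lesssim1 .
\]

Finally, $zf\lesssim\sum z\delta^{-3}M(\delta)$. The terms with $\delta\ge z$ contribute $O(\Gamma)$. Those with $\delta\le\min(z,z^{-1})(1+r)^{-n}$ contribute $O(1)$ by the bound on $q$. There remain $O(\log(2+r)+\log_+z)$ terms, each of size $O(\min(1,z^{-2}))$. This proves (d).
\end{proof}

\subsection{Existence on a uniform time interval}

\begin{lemma}\label{exist}
Let $\xi_0\in C_c^\infty(\R_+\times\R^4)$ be a function of $(r,z)$ with $0\le\xi_0\le1$, and assume $\Gamma(0),Z(0)\le1$. There is $T_0=T_0(n)\in(0,1]$ such that, for each $\nu\in(0,1]$, the $H^\infty$ solution of \eqref{NS} exists on $[0,T_0]$ and has admissible vorticity. Moreover $Z$ is non-increasing, and $\xi\le1+3\nu$ for $r\ge1$. If $\nu$ is sufficiently small, depending on $\xi_0$, then
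\begin{equation}\label{decay}
g\le3(1+r)^{n-1}\exp(\nu^{-1/2}-|X|).
\end{equation}
\end{lemma}

\begin{proof}
The local $H^\infty$ solution keeps its symmetry by uniqueness. By the standard $H^m$ energy estimate, it continues as long as $\int\|u\|_{L^\infty}^2dt$ is finite. While it exists, $g$ solves
\begin{equation}\label{geq}
\rd_tg+u\cdot\nb g-(n-1)\frac{u_r}rg-\nu\Delta_{n+7}g=0
\end{equation}
on $\R^{n+7}$, with smooth bounded coefficients. So $g\ge0$, and $g$ and its derivatives decay exponentially. Integration by parts in \eqref{vort} gives $\Gamma'\le0$ and
\[
Z'=-\int_0^\infty zu_z(0,z)^2dz-2n\iint\frac zru_r^2-\nu(n+1)\int_0^\infty z^3g(0,z)\,dz\le0 .
\]

Let $\bar g=r^{n-1}+\nu e^{C_0t}(1+r^{n-1})$. The operator in \eqref{geq} maps $\bar g$ to
\[
-2n(n-1)\nu r^{n-3}+\nu e^{C_0t}\Big(C_0(1+r^{n-1})-(n-1)\frac{u_r}r-2n(n-1)\nu r^{n-3}\Big).
\]
By Lemma~\ref{vel}(c), this is nonnegative for a large $C_0=C_0(n)$ as long as $\omega$ is admissible. Define $T_0$ by $e^{C_0T_0}=3/2$. Since $r\bar g\le\frac52(r+r^n)$ on $[0,T_0]$, comparison and continuity show that $g\le\bar g$ and that $\omega$ stays admissible. Lemma~\ref{vel}(b) and $2\nu\int\cE\,dt\le E(0)$ then give existence up to $T_0$.

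Finally, for a large $C_1$ depending on $\xi_0$, the function
\[
\bar g\,\exp\Big(C_1+\int_0^t(\|u\|_{L^\infty}+C)\,dt'-\sqrt{1+|X|^2}\Big)
\]
is also a supersolution that dominates $g$ initially. The integral is $O(1+(E(0)/\nu)^{2/5})$, and \eqref{decay} follows.
\end{proof}

\subsection{The kinetic energy and mixed moments}
In this subsection $\omega$ is admissible, and $g$ is smooth and rapidly decaying. Then $\varphi=O(|X|^{-n-5})$ at infinity and $\psi=O(r^{n+1}z^2)$, so no boundary terms arise below.

\begin{lemma}\label{hardy}
Let $W(r)>0$ be smooth, and suppose that $\gamma=rW'/W$ is non-increasing with values in $[-2n/9,n/2]$. Then
\[
\iint z^iW|u|^2r^nz\le9\iint z^iW\psi\omega\quad(i=0,1),\qquad \iint W\psi\omega\lesssim\iint W|u|^2r^nz .
\]
\end{lemma}

\begin{proof}
For fixed $z$, let $I=\int(n+1-\gamma)\psi^2Wr^{-n-2}dr$ and $I_1=\int(\rd_r\psi)^2Wr^{-n}dr$. Integration by parts gives $I=2\int\psi\,\rd_r\psi\,Wr^{-n-1}dr\le2(2I/n)^{1/2}I_1^{1/2}$, so $I\le8I_1/n$. Next,
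\[
\iint z^iW\psi\omega=\iint z^iW|u|^2r^nz+\iint\frac{\psi\,\nb\psi\cdot\nb(z^iW)}{r^nz}.
\]
The last claim follows from the Cauchy--Schwarz inequality. For the first, integrate the last term by parts. The part with $z$-derivatives is nonnegative. For the part with $r$-derivatives, use
\[
\frac12\int\psi^2(r^{-n}W')'dr=\frac12\int\big(r\gamma'-\gamma(n+1-\gamma)\big)\psi^2Wr^{-n-2}dr\le\frac n9I\le\frac89I_1 . \qedhere
\]
\end{proof}

For $1\le R_*\le\infty$ define
\begin{equation}\label{ydef}
y(r)=r^{n/2}\Big(1+\frac r{R_*}\Big)^{-n/2-\alpha},\qquad\Theta=r^nz^2y,\qquad\cY=\iint\Theta\,\omega .
\end{equation}
Let $\mathcal L^*=r^n\rd_rr^{-n}\rd_r+z\rd_zz^{-1}\rd_z$ be the adjoint of the viscous operator in \eqref{vort}.

\begin{lemma}\label{moment}
If $\cY\le1$, then, with constants independent of $R_*$,
\[
\iint\big(u\cdot\nb\Theta+|\mathcal L^*\Theta|\big)\omega+c\iint\frac yr\psi\omega\le C(\cY+Z).
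\]
\end{lemma}

\begin{proof}
Put $\tilde y=y'+ny/r$. Then $\tilde y\ge y/r$ and $|\tilde y'|\lesssim y/r^2$. Hence $|\mathcal L^*\Theta|=r^nz^2|\tilde y'|\lesssim\Theta+z^2$, which handles the viscous term.

The field $(r^nz)^{-1}(\rd_z\Theta,-\rd_r\Theta)=(2y,-z\tilde y)$ is divergence-free in $\R^d$. Pairing it with the identity $u\cdot\nb u=\frac12\nb|u|^2+\omega(-u_z,u_r)$ gives
\[
\iint u\cdot\nb\Theta\,\omega=\iint\big(2y'u_r^2-\tilde yu_z^2-z\tilde y'u_ru_z\big)r^nz .
\]
We have $y'\le-\alpha y/(2r)$ for $r\ge CR_*$. So the quadratic form is at most $(-cy/r+CW_1+Czy/r^2)|u|^2$, where
\[
W_1=r^{n/2-1}(1+r/R_*)^{1-n/2-2n/9}.
\]
Lemma~\ref{hardy} applies to $y/r$, $W_1$ and $y/r^2$, and yields
\[
\iint u\cdot\nb\Theta\,\omega+c\iint\frac yr\psi\omega\lesssim\iint\Big(\frac{W_1f}y+\frac{zf}{r^2}\Big)\Theta\,\omega .
\]
Since $Z_r\lesssim(r^ny)^{-1}$, Lemma~\ref{vel}(a) gives
\begin{equation}\label{slow}
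f+|u|\lesssim(1+r/R_*)^{(n+2\alpha)/5}.
\end{equation}
By this and Lemma~\ref{vel}(d), the last bracket is $O(1+r^{-2})$. Finally, $(1+r^{-2})\Theta\lesssim\Theta+z^2$.
\end{proof}

\section{An eroding Hill vortex}\label{sec3}

\subsection{Moving variables and the first-order shape}
Given positive functions $R(t)$ and $\ell(t)$, write $X=Re_1+\ell x$ and
\begin{gather*}
\rho=|x|,\qquad\mu=x_1/\rho,\qquad s=z/\ell,\qquad\sigma=\sqrt{1+\mu},\\
\eps=n\ell/R,\qquad a=\eps^{1/3},\qquad\Lambda=1/a,\qquad\kappa=(r/R)^n=(1+\eps x_1/n)^n .
\end{gather*}
The quantity $\sigma$ is comparable to the angular distance from the rear direction $-e_1$. We define a velocity scale, a time variable, a viscosity and two rates by
\[
\cV=\frac{R^n\ell^2}5,\qquad\frac{d\tau}{dt}=\frac\cV\ell,\qquad\tilde\nu=\frac\nu{\cV\ell},\qquad\frac{dR}{d\tau}=U\ell,\qquad\frac{d\ell}{d\tau}=-\lambda\ell,
\]
with $\tau=0$ at $t=0$. For a function $H(x_1,s)$, let $\vv[H]$ be the field with $(x_1,s)$-components $(2H+s\rd_sH,-s\rd_1H)$. In the coordinates $(\rho,\mu)$,
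\begin{equation}\label{polar}
\vv[H]\cdot\nb\rho=-\rd_\mu\big((1-\mu^2)H\big),\qquad\vv[H]\cdot\nb\mu=(1-\mu^2)\rho^{-2}\rd_\rho(\rho^2H).
\end{equation}
A dot denotes $\rd_\tau+V\cdot\nb_x$, where $V=\kappa^{-1}\vv[G]-Ue_1+\lambda x$ and $G=\kappa f/\cV$. Equation \eqref{vort} becomes
\begin{equation}\label{xieq}
\dot\xi=\tilde\nu\Big(\Delta\xi+\frac{3n\ell}r\rd_1\xi+\frac{2n(n-1)\ell^2}{r^2}\xi\Big).
\end{equation}
The function $F=\kappa^{-1/2}G$ satisfies
\begin{equation}\label{Feq}
-\Delta F+\frac{n(n+2)}4\,\frac{\ell^2}{r^2}F=5\kappa^{3/2}\xi .
\end{equation}

Let $\NN=5(-\Delta)^{-1}$, and let $B$ be the unit ball of $\R^5$. Hill's vortex corresponds to $F_0=\NN[\one_B]$, which equals $\frac56-\frac12\rho^2$ in $B$ and $\frac13\rho^{-3}$ outside. Its velocity in the moving frame is $V_0=\vv[F_0]-\frac23e_1$. With $p(\rho)=\rho^2(\frac13-F_0)$,
\begin{equation}\label{hill}
V_0\cdot\nb p=-2\mu\,\frac{p'}{\rho^2}\,p,\qquad V_0\cdot\nb\mu=-(1-\mu^2)\frac{p'}{\rho^2}.
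\end{equation}
The function $p$ is $C^{1,1}$ and increasing for $\rho>4/5$, with $p(1)=0$ and $p'(1)=1$.

By \eqref{Feq}, the first-order correction to $G$ for $\xi=\one_B$ is $\eps G_1$, where $G_1=\frac12x_1F_0+\frac32\NN[x_1\one_B]$. On the unit sphere $\NN[x_1\one_B]=\mu/7$, so $G_1=\frac8{21}\mu$ there. We will take $\lambda$ close to $\frac27\eps$. The first-order correction to $V$ is then $\eps V^{(1)}$, where
\begin{equation}\label{V1}
V^{(1)}=\vv[G_1]-x_1\vv[F_0]+\tfrac27x,\qquad V^{(1)}\cdot\nb\rho=\tfrac{10}{21}\mu^2-\tfrac2{21}\quad\text{on }\rho=1 .
\end{equation}

For a density on $S^4$, let $K$ denote the restriction to $S^4$ of its potential $\NN$. If $P_k$ is the Legendre polynomial, then $P_k'(\mu)$ is a spherical harmonic of degree $k-1$ on $S^4$. Hence $KP_k'=\frac5{2k+1}P_k'$.

\begin{lemma}\label{shape}
There is a smooth function $\eta$ on $(-1,1]$ such that
\begin{gather}
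\rd_\mu\big((1-\mu^2)(1-K)\eta\big)+\tfrac{10}{21}\mu^2-\tfrac2{21}=0,\label{etaeq}\\
\Big|\rd_\mu^j\Big(\eta-\frac4{63\,\sigma^2}\Big)\Big|\lesssim\sigma^{-1-2j}\qquad(j=0,1,2).\label{etabd}
\end{gather}
\end{lemma}

\begin{proof}
Define
\[
\frac{63}4\eta=\frac1{1+\mu}-\frac{15}4+\frac5{12}\int_0^1\frac{5-3t^2-2t^3}{t^2}\Big((1+2\mu t+t^2)^{-3/2}-1+3\mu t\Big)dt .
\]
The polynomial $5-3t^2-2t^3$ vanishes at $t=1$, and $1+2\mu t+t^2=(1-t)^2+2t\sigma^2$. This gives \eqref{etabd}, and in particular $\eta\in L^1(S^4)$.

The coefficient of $P_k'$ in $(1+\mu)^{-1}$ is $a_k=(-1)^{k-1}\frac{2k+1}{k(k+1)}$. Since $(1+2\mu t+t^2)^{-3/2}=\sum_{k\ge1}(-t)^{k-1}P_k'$, the other two terms contribute $\frac5{2(k-2)}a_k$ for $k\ne2$. Now $1-K$ multiplies $P_k'$ by $\frac{2(k-2)}{2k+1}$. Therefore
\[
\frac{63}4(1-K)\eta=\frac1{1+\mu}-a_2P_2'=\frac1{1+\mu}+\frac52\mu,
\]
which implies \eqref{etaeq}.
\end{proof}

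\subsection{The initial data and the bootstrap assumptions}\label{sec32}
Let $\eps$ be small. On $\{\rho>4/5\}$ put $h=p(\rho)-\eps\eta(\mu)$. The \emph{reference vortex} is
\[
\Omega=\{\rho\le4/5\}\cup\{h<0\}=\{\rho<\rho_*(\mu)\}.
\]
It contains a tube of radius $\approx\eps^{1/2}$ around the negative $x_1$-axis. Fix a smooth non-increasing $\vartheta:\R\to[1,2]$ with $\vartheta=1$ on $[2,\infty)$ and $\vartheta'<0$ on $[-1,1]$. We surround $\rd\Omega$ by the \emph{layer}
\[
\cS=\{|Q|<1\},\qquad Q=\frac{100\,e^{\sigma^\alpha}}{\vartheta(x_1+\Lambda)}\,\frac{\sigma^2h}\eps .
\]
On $\cS$ we have $\sigma^2|h|\le\eps/50$. Since $\frac1{50}<\frac4{63}$, \eqref{etabd} gives
\begin{equation}\label{geom}
\begin{gathered}
|\rho-1|\lesssim\eps\sigma^{-2}\le a\quad\text{on }\cS\cap\{\sigma\ge a\},\\
\sigma^2p\approx\eps,\quad\rho-1\gtrsim a,\quad\eps^{1/2}\lesssim s\lesssim a\quad\text{on }\cS\cap\{\sigma\le2a\}.
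\end{gathered}
\end{equation}

Let $dm=\rho^2d\rho\,d\mu=s\,ds\,dx_1$. Fix a smooth non-decreasing $\chi_0$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Fix a cutoff $\beta(\rho)$ supported in $(0.9,1.1)$ and equal to $1$ near $1$. Put $\chi=\chi_0(\sigma/a)$, $b=\sigma^2\chi$, and
\[
L_k=\tfrac12(P_k+P_{k-1}),\qquad A_k=\int\beta\chi L_k(\mu)\,(\xi-\one_\Omega)\,dm\qquad(k\ge1).
\]
Note that $L_k(-1)=0$. We determine $R$ and $\ell$ by the ordinary differential equations
\begin{equation}\label{mod}
U=\tfrac23+\tilde U,\quad\lambda=\tfrac27\eps+\tilde\lambda,\qquad\tilde U=\tfrac43A_1+\tfrac53A_2,\quad\tilde\lambda=A_2-A_1,
\end{equation}
with $R(0)=R_0$ and $\ell(0)=R_0^{-3n/7}$. Their right-hand sides are locally Lipschitz in $(R,\ell)$.

The datum $\xi_0$ is a radial mollification in $\R^5$ of the indicator function of $\Omega\cap\{x_1>-\Lambda-\frac32\}$. We choose the mollification scale so small that
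\begin{itemize}
\item $\xi_0$ is supported in $(\Omega\cup\cS)\cap\{x_1>-\Lambda-2\}$;
\item $\xi_0=\one_\Omega$ on $\{x_1\ge-\Lambda-1\}\setminus\{|Q|<\frac12\}$;
\item $\int_{\rho<2}|\xi_0-\one_\Omega|\,dm\le\eps^4$.
\end{itemize}
The velocity $u_0$ is given by \eqref{BS} and belongs to $H^\infty$. By scaling,
\begin{equation}\label{init}
\Gamma(0)\approx R_0^{-2n/7},\qquad Z(0)\approx R_0^{-8n/7},\qquad E(0)\approx1,
\end{equation}
so Lemma~\ref{exist} applies. We take $R_0$ large, and then $\nu$ small depending on the datum. The symbol $o(1)$ refers to $R_0\to\infty$, uniformly in $t$ and $\nu$. The symbols $\lessapprox$ and $\tilde O$ allow an extra power of $\log(1/\eps)$.

We measure the perturbation in the layer by
\[
w=(\min(\xi,1)-\one_\Omega)\one_\cS,\qquad D=\int b^2hw\,dm,\qquad\zeta=b\int w\rho^2d\rho,\qquad\bar\zeta=b\int|w|\rho^2d\rho .
\]
We have $hw\ge0$ and $|w|\le1$, and $|h|\approx|\rho-\rho_*|$ on the support of $bw$. Rearranging $w$ along each ray therefore gives
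\begin{equation}\label{coer}
\|\bar\zeta\|_{L^2(d\mu)}^2\lesssim D .
\end{equation}
The \emph{wake} and its moment are
\[
\omega^{\rm w}=\chi_0(-4x_1/\Lambda)\,\omega,\qquad\cM=\iint r^{3n/2}z^2\omega^{\rm w}.
\]

Let $N=2n+2$. Until Section~\ref{sec44} we work on an interval $[0,t_1]\subset[0,T_0]$ on which \eqref{mod} has a solution,
\begin{equation}\label{visc}
\tilde\nu\le\eps^{3.1},
\end{equation}
and the following assumptions hold:
\begin{itemize}
\item[(B1)] $\frac12\le\ell R^{3n/7}\le2$;
\item[(B2)] in $\{x_1\ge-\Lambda\}$, we have $\xi\ge1-\nu^N$ on $\Omega\setminus\cS$, and $\xi\le\nu^N$ outside $\Omega\cup\cS$;
\item[(B3)] $D\le\eps^{3.06}$;
\item[(B4)] $\cM\le1$.
\end{itemize}
Then $\nu\le\tilde\nu\lesssim\nu/\eps$, and $\xi=\one_\Omega+w+O(\nu)$ in $\{x_1\ge-\Lambda\}$. Consequently
\begin{equation}\label{Ak}
A_k=\int_{-1}^1L_k\,\sigma^{-2}\zeta\,d\mu+O_k(\nu),
\end{equation}
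and \eqref{coer} gives $|\tilde U|+|\tilde\lambda|\le\eps^{3/2}$. Thus $R$ increases, and
\begin{equation}\label{scales}
\eps\approx R^{-1-3n/7},\qquad\frac{dR}{dt}\approx\cV\approx R^{n/7},\qquad d\tau\approx\frac{dR}{\eps R},\qquad\Big|\frac{d\eps}{d\tau}\Big|\lesssim\eps^2,\qquad\tau\lesssim\frac1\eps .
\end{equation}

\subsection{The velocity in the layer}
We split the vorticity into three parts. The \emph{near} part lies in $\mathcal N=(\Omega\cup\cS)\cap\{x_1\ge-\Lambda\}$, the \emph{far} part lies in $\{x_1<-\Lambda\}$, and the rest is \emph{negligible}. Indeed, by (B2) and \eqref{decay}, the last part and its potential satisfy
\begin{equation}\label{neg}
g\lesssim\nu^2(1+|X|)^{-3n},\qquad\varphi+|\nb_X\varphi|\lesssim\nu^2(1+|X|)^{-n-5}.
\end{equation}

Let $\cT=(\cS\cup(\Omega\triangle B))\cap\{x_1\ge-\Lambda\}$, $\cT_0=\cT\cap\{\sigma\le2a\}$ and $\cT_1=\cT\cap\{\sigma\ge a\}$. We claim that, for $j=0,1$ and $\rho\ge4/5$,
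\begin{equation}\label{pot}
\int_{\cT_1}\frac{dx'}{|x-x'|^{3+j}}\lessapprox\frac\eps{(\sigma+a)^{1+j}},\qquad
\int_{\cT_0}\frac{dx'}{|x-x'|^{3+j}}\lesssim\frac{a^5}{(\sigma+a)^{3+j}},
\end{equation}
and that both integrals are $O(\eps^{2/5})$ if $\rho\ge3$.

The part of $\cT_1$ with $\sigma'\approx\delta$ has thickness $O(\eps\delta^{-2})$ and volume $O(\eps\delta^2)$. It contributes $\tilde O(\eps\delta^2(\sigma+\delta)^{-3-j})$, and we sum over dyadic $\delta$. Next,
\[
|\cT_0|\lesssim\int_1^{2\Lambda}\rho^4\min(a^4,\eps^2p^{-2})\,d\rho\lesssim a^5,
\]
and the part of $\cT_0$ in $\{\rho\ge2\}$ has volume $O(\eps^2)$ per unit length. The remaining claims follow from these facts and the inequality
\begin{equation}\label{rearr}
\int|x-x'|^{-3-j}|k(x')|\,dx'\lesssim\|k\|_{L^1}^{(2-j)/5}\qquad\text{for }|k|\le1 .
\end{equation}

Put $G_\eta=\NN[\chi(\one_\Omega-\one_B)]$ and $G_w=\NN[\chi w]$.

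\begin{lemma}\label{decomp}
For $j=0,1$ the following hold.
\begin{itemize}
\item[(a)] On $\cT_1$, we have $|\nb^jG_\eta|+|\nb^jG_w|\lessapprox\eps\sigma^{-1-j}$ and
\[
|\nb^j(G-F_0-\eps G_1-G_\eta-G_w)|\lessapprox a^5\sigma^{-3-j}.
\]
\item[(b)] On $\cS\cap\{\sigma\le a,\ x_1\ge-\Lambda-1\}$, the quantity $|\nb^j(G-F_0)|$ is $o(1)$. It is $\tilde O(a^{2-j})$ if $\rho\le3$, and $O(\eps^{2/5})$ if $\rho\ge3$ and $x_1\ge1-\Lambda$.
\item[(c)] On $\{-\Lambda-1\le x_1\le-\Lambda/4\}$, we have $\dot x_1=-\frac23+o(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
The negligible part contributes $O(\nu^2)$. By \eqref{ker}, the far vorticity in $\{r'\le R/2\}$ contributes $O(\cV^{-1}R^{-n-4}(Z+\cM))=O(\eps^2)$ to $\nb^jG$ at the points considered in (a) and (b). For the far vorticity in $\{r'\ge R/2\}$, (B4) and $n\ge17$ give
\[
\int\xi\,dx\lesssim R^{-5n/2}\ell^{-5}\approx R^{-5n/14}\lesssim a^2 .
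\]
Its contribution to $\nb^jG$ is $O(a^{2/5})$ by \eqref{rearr}, and is $O(a^2(x_1+\Lambda)^{-3-j})$ for $x_1>-\Lambda$. In particular it is $O(a^5)$ for $\rho\le3$.

For the near part, \eqref{ker} gives $0\le F\lesssim\min(1,r/R)^2\,\NN[\one_{\mathcal N}]$. The potential term in \eqref{Feq} is thus bounded by $C\eps^2\NN[\one_{\mathcal N}]$. We extend $F$ by zero to $r<0$ and invert $-\Delta$. Since $|x|^{-3-j}*|x|^{-3}=C|x|^{-1-j}$ in $\R^5$, the contribution of the near part to $G$ is
\[
\kappa^{1/2}\NN[\kappa^{3/2}\xi\one_{\mathcal N}]+O(\eps^2)\quad\text{in }C^1(\{\rho\le2\Lambda\}).
\]
Here $\kappa=1+\eps x_1+O(\eps^2x_1^2)$, and
\[
\xi\one_{\mathcal N}=\one_B+\chi(\one_\Omega-\one_B)+\chi w+O(\one_{\cT_0})+O(\nu\one_{\mathcal N}).
\]
Now (a) and (b) follow from \eqref{pot}.

For (c), apply \eqref{slow} with $R_*=\infty$ to $\omega^{\rm w}$. The velocity of the wake is $O(1)$, which is $O(\cV^{-1})$ in the moving variables. The velocity of $\omega-\omega^{\rm w}$ in this region is $O(\eps^{2/5})$ by \eqref{ker2} and \eqref{pot}. Finally, $\lambda x_1=O(a^2)$.
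\end{proof}

\begin{lemma}\label{proj}
Let $j\in\{0,1\}$, and let $\mathfrak n$ be a signed measure carried by $\cT_1$. Suppose that the radial projection of $|\mathfrak n|$ to $S^4$ has density $O(\eps\sigma^{-2-j})$. Suppose also that the projection of $\mathfrak n$ has density $k+O(\eps^2\sigma^{-4-j})$, where $k=0$ for $\sigma<a$. Then on $\cT_1$,
\[
\NN[\mathfrak n](x)=Kk(x/\rho)+\tilde O(a^5\sigma^{-3-j}).
\]
\end{lemma}

\begin{proof}
Let $\theta=x/\rho$ and $\theta'=x'/\rho'$. Since $|x-x'|^2=(\rho-\rho')^2+\rho\rho'|\theta-\theta'|^2$,
\[
\big||x-x'|^{-3}-|\theta-\theta'|^{-3}\big|\lesssim\frac1{|\theta-\theta'|^3}\min\Big(1,\frac{\eps\sigma^{-2}+\eps(\sigma')^{-2}}{|\theta-\theta'|}\Big).
\]
Integrate this against $\eps(\sigma')^{-2-j}$ over $\{\sigma'\ge a\}$. The region $\sigma'\ge\sigma/2$ gives $\tilde O(\eps^2\sigma^{-4-j})$, and the rest gives $\tilde O(\eps^2a^{-j}\sigma^{-4})$. The error in the density gives $\tilde O(\eps^2a^{-j}\sigma^{-3})$. All three are acceptable, because $\eps=a^3$ and $\sigma\ge a$.
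\end{proof}

The field $\vv[\NN[k]]=\int\mathsf K(x,x')k(x')\,dm'$ is the usual three-dimensional axisymmetric velocity with vorticity $5sk$. Let $\delta$ be the distance between $x$ and $x'$ in the $(x_1,s)$ half-plane, and let $\Sigma=s+s'+\delta$. The standard asymptotics of this kernel (see \cite[Section 2]{FS} or \cite[Section 2.2]{EY}) give
\begin{equation}\label{axi}
|\mathsf K(x,x')|\lesssim\frac{(s')^2}{\delta\,\Sigma^2},\qquad|\mathsf K(x,x')+\mathsf K(x',x)|\lesssim\frac1\Sigma\log\frac{2\Sigma}\delta .
\end{equation}

\begin{lemma}\label{level}
On $\cS\cap\{\sigma\ge a\}$ we have
\begin{gather}
\dot\mu=-(1-\mu^2)(1+\tilde O(a)),\label{mudot}\\
\dot h=-2\mu h+\vv[G_w]\cdot\nb\rho+\tilde\lambda-\tilde U\mu+\tilde O(a^5\sigma^{-3}),\label{hdot}\\
G_w=K(\sigma^{-2}\zeta)+\tilde O(a^5\sigma^{-3}),\qquad\sigma^2|\vv[G_w]|\lesssim D^{1/3}.\label{Gw}
\end{gather}
In \eqref{hdot} one may replace $\nb\rho$ by $\nb h$.
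\end{lemma}

\begin{proof}
Let $\tilde V=V-V_0$. By Lemma~\ref{decomp}(a) and \eqref{polar},
\[
|\tilde V\cdot\nb\rho|\lessapprox\eps\sigma^{-1},\qquad|\tilde V\cdot\nb\mu|\lessapprox(1-\mu^2)\eps\sigma^{-2},
\]
and the same bounds hold for $\vv[G_w]$. With \eqref{hill} this gives \eqref{mudot}. We have $p'=1+O(\eps\sigma^{-2})$ and $|\eta'|\lesssim\sigma^{-4}$. For either field, replacing $\nb h$ by $\nb\rho$ therefore costs $\tilde O(\eps^2\sigma^{-4})$, and $\eps^2\sigma^{-4}\le a^5\sigma^{-3}$. Similarly, \eqref{hill} gives
\[
\rd_\tau h+V_0\cdot\nb h=-2\mu h+\eps\,\rd_\mu\big((1-\mu^2)\eta\big)+O(\eps^2\sigma^{-4}).
\]

Apply Lemma~\ref{proj} with $j=0$ to $\chi(\one_\Omega-\one_B)$, and with $j=1$ to its derivatives along the rotation fields of $\R^5$, which commute with $\NN$. The hypotheses hold with $k=\eps\chi\eta$ and its derivatives, because $\rho_*-1-\eps\eta$ is $O(\eps^2\sigma^{-4})$ and has angular derivative $O(\eps^2\sigma^{-5})$. By \eqref{etabd}, removing the factor $\chi$ from $k$ changes the results by $O(a^5\sigma^{-3-j})$. Hence
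\[
\vv[G_\eta]\cdot\nb\rho=-\eps\,\rd_\mu\big((1-\mu^2)K\eta\big)+\tilde O(a^5\sigma^{-3}).
\]
By Lemma~\ref{decomp}(a) and \eqref{V1},
\[
\tilde V\cdot\nb\rho=\eps\big(\tfrac{10}{21}\mu^2-\tfrac2{21}\big)+\vv[G_\eta+G_w]\cdot\nb\rho+\tilde\lambda-\tilde U\mu+\tilde O(a^5\sigma^{-3}).
\]
The terms of order $\eps$ cancel by \eqref{etaeq}, which proves \eqref{hdot}.

The first part of \eqref{Gw} is Lemma~\ref{proj} applied to $\chi w$. For the second, $s'\lesssim\sigma'$ and $\sigma\le\sigma'+C\delta$ imply $\sigma s'\lesssim\sigma'\Sigma$. So \eqref{axi} and \eqref{coer} give, for every $\delta_1>0$,
\[
\sigma^2|\vv[G_w]|\lesssim\int\frac{b|w|}\delta\,dm'\lesssim\delta_1+\int_{-1}^1\frac{\bar\zeta(\mu')\,d\mu'}{|\mu-\mu'|+\delta_1}\lesssim\delta_1+\Big(\frac D{\delta_1}\Big)^{1/2}.
\]
Take $\delta_1=D^{1/3}$.
\end{proof}

\section{Persistence of the vortex}\label{sec4}

We now improve (B2), (B3) and (B4) in turn.

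\subsection{Confinement of the transition layer}

\begin{lemma}\label{funnel}
On $\{\frac12\le|Q|<1,\ x_1\ge-\Lambda-1\}$ we have $\dot Q/Q\le-\eps^{0.35}$.
\end{lemma}

\begin{proof}
Let $h_1=\sigma^2h$, so that $|h_1|\approx\eps$ on this set. Then
\begin{equation}\label{Qdot}
\frac{\dot Q}Q=\frac{\dot h_1}{h_1}+\frac\alpha2\sigma^\alpha\frac{\dot\mu}{1+\mu}-\frac{\vartheta'}\vartheta\Big(\dot x_1+\frac{d\Lambda}{d\tau}\Big)+O(\eps).
\end{equation}
We have $d\Lambda/d\tau=O(a^2)$. By Lemma~\ref{decomp}(c), the third term is nonpositive, and it is at most $-c$ if $|x_1+\Lambda|\le1$.

\smallskip\noindent\emph{Case 1: $\sigma\ge a$.} Lemma~\ref{level} and (B3) give $\dot h_1=-(1+\mu)h_1+O(\eps^{1.02})$. Thus
\[
\frac{\dot Q}Q\le-(1+\mu)-\frac\alpha2\sigma^\alpha(1-\mu)+C\eps^{0.02}\le-c\,\eps^{\alpha/3}.
\]

\smallskip\noindent\emph{Case 2: $\sigma\le a$.} Put
\[
\mathfrak e=\frac{|(V-V_0)\cdot\nb\rho|}{\rho-1}+\frac{|(V-V_0)\cdot\nb\mu|}{1+\mu}.
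\]
By \eqref{polar}, \eqref{geom} and Lemma~\ref{decomp}(b), $\mathfrak e=o(1)$. Since $\rho\le2\Lambda$, the same estimates give $\mathfrak e\lesssim\eps^{1/15}/\rho$ if $x_1\ge1-\Lambda$. In this region $p'/\rho^2\approx1/\rho$ and $p'/p\lesssim1/(\rho-1)$. By \eqref{hill},
\[
V_0\cdot\nb\log(\sigma^2p)=-\sigma^2\frac{p'}{\rho^2},\qquad\frac{\dot\mu}{1+\mu}=-(1-\mu)\frac{p'}{\rho^2}+O(\mathfrak e).
\]
Also $\sigma^2p\approx\eps$ and $\rd_\mu(\sigma^2\eta)=O(\sigma^{-1})$. It follows that $|\dot h_1|\lesssim\eps(\mathfrak e+a/\rho)$. Since $\sigma\ge\eps$, the terms of \eqref{Qdot} other than the third add up to at most
\[
-c\,\eps^\alpha/\rho+C(\mathfrak e+a/\rho).
\]
For $x_1\ge1-\Lambda$ this is at most $-c\,\eps^{\alpha+1/3}$. For $|x_1+\Lambda|\le1$ it is $o(1)$, and the third term dominates.
\end{proof}

\begin{proposition}\label{pB2}
Assumption \textup{(B2)} holds with $\frac12\nu^N$ in place of $\nu^N$.
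\end{proposition}

\begin{proof}
Let $\mathcal P=\rd_\tau+V\cdot\nb-\tilde\nu(\Delta+\frac{3n\ell}r\rd_1)$. In $\{x_1>-\Lambda-1\}$ we have $r\ge1$. By \eqref{xieq}, the functions $1-\xi$ and $\frac12e^{-2n^2\nu t}\xi$ are subsolutions of $\mathcal P$ there, and both are at most $1$.

Let $\phi$ be either $2-2|Q|$ or $-x_1-\Lambda$. Where $0<\phi<1$, Lemmas~\ref{funnel} and \ref{decomp}(c) give $\dot\phi\ge\eps^{0.35}$. There we also have $|\nb\phi|^2+|\nb^2\phi|\lesssim\eps^{-2}$. Indeed, the first two derivatives of $\sigma^2p$ are bounded, and those of order $j$ of $\sigma^2\eta$ and $\sigma^\alpha$ are $O((\rho\sigma)^{-j})=O(\eps^{-j/2})$. So for an integer $M\ge3$,
\[
\mathcal P\phi_+^M\ge M\phi_+^{M-2}\big(\eps^{0.35}\phi-C_M\tilde\nu\eps^{-2}\big)\ge-C_M(\tilde\nu\eps^{-2.35})^{M-1}.
\]
From \eqref{visc} and $\tilde\nu\lesssim\nu/\eps$ we get $\tilde\nu\eps^{-2.35}\le\nu^{1/10}$. For a large $M=M(n)$, the function
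\[
\Phi=(2-2|Q|)^M\one_\cS+(-x_1-\Lambda)_+^M+\nu^{N+2}\tau
\]
is therefore a supersolution in $\{x_1>-\Lambda-1\}\setminus\{|Q|\le\frac12\}$. It is at least $1$ on the lateral boundary. It is $C^1$, and $C^2$ on each side of $\rho=1$, which suffices for the maximum principle.

By the choice of $\xi_0$, comparison gives $1-\xi\le\Phi$ on the part of this domain inside $\Omega$. It gives $\frac12e^{-2n^2\nu t}\xi\le\Phi$ on the part outside. On $\{x_1\ge-\Lambda\}\setminus\cS$ we have $\Phi=\nu^{N+2}\tau\le\nu^{N+1}$.
\end{proof}

\subsection{Damping of boundary perturbations}

\begin{proposition}\label{pB3}
We have $D\lesssim\eps^{3.1}$.
\end{proposition}

\begin{proof}
Let $\Phi(x_1,s,\tau)$ be supported in $\{\sigma\ge a\}\cap\operatorname{supp}\beta$. Suppose that $\Phi$ is bounded in $W^{2,\infty}$ and that $\rd_\tau\Phi$ is bounded. The divergence of $V$ with respect to $dm$ is $O(\eps)$. The viscous terms in \eqref{xieq} contribute $O(\tilde\nu)$ to the derivative of $\int\Phi\xi\,dm$ after integration by parts, including the boundary term on $s=0$. Hence
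\begin{equation}\label{test}
\frac d{d\tau}\int\Phi(\xi-\one_\Omega)\,dm=\int\big(\dot\Phi+O(\eps)\Phi\big)w\,dm+\int_{-1}^1\Big[\Phi\dot h\,\frac{\rho^2}{p'}\Big]_{\rho=\rho_*}d\mu+O(\tilde\nu).
\end{equation}
Note that \eqref{mudot} and \eqref{scales} give $-C\le\dot\chi\le0$ on $\cS$.

\medskip\noindent\textbf{Step 1: Decay of $D$ up to finitely many moments.}
Take $\Phi=\beta b^2h$, and let $\tilde D=\int\Phi(\xi-\one_\Omega)\,dm=D+O(\nu)$. The boundary term in \eqref{test} vanishes. We have $\dot b\le-(1-\mu+o(1))b$ and $hw\ge0$. So \eqref{hdot} and \eqref{coer} give
\begin{equation}\label{Ddot}
\frac{d\tilde D}{d\tau}\le-(2-o(1))D+\mathcal Q+C\sqrt D\,\big(|A_1|+|A_2|+\eps^{1.6}\big)+C\tilde\nu,
\end{equation}
where $\mathcal Q=\int b^2w\,\vv[G_w]\cdot\nb\rho\,dm$. Let $Y=\chi\sigma^4\nb\rho$. Symmetrization gives
\[
\mathcal Q=\iint\mathsf k\,(bw)(x)(bw)(x')\,dm\,dm',\qquad
\mathsf k=\frac{\mathsf K(x,x')\cdot Y(x)+\mathsf K(x',x)\cdot Y(x')}{2\sigma^2(\sigma')^2}.
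\]
We claim that $|\mathsf k|\lesssim\Sigma^{-1}\log(2\Sigma/\delta)$ on the support of the integrand. If $\sigma/2\le\sigma'\le2\sigma$, this follows from \eqref{axi}, $|Y(x)-Y(x')|\lesssim\sigma^3\delta$ and $\Sigma\lesssim\sigma$. Otherwise $\delta\gtrsim\sigma+\sigma'\gtrsim\Sigma$, and the first bound in \eqref{axi} suffices.

Writing $\mu=\cos\theta$, we obtain
\[
|\mathsf k|\lesssim(\sin\theta+\sin\theta')^{-3/4}|\theta-\theta'|^{-1/4}\in L^2(d\mu\,d\mu').
\]
For distinct $\mu,\mu'\in(-1,1)$, the kernel $\mathsf k$ converges as $\eps\to0$ to a fixed function $\mathsf k_0(\mu,\mu')$, uniformly across the layer. By dominated convergence,
\[
\mathcal Q=\iint\mathsf k_0\,\zeta(\mu)\zeta(\mu')\,d\mu\,d\mu'+o(1)\|\bar\zeta\|_{L^2}^2 .
\]
Approximate $\mathsf k_0$ in $L^2$ by a polynomial, and use \eqref{coer}. We find an absolute constant $J_0\ge3$ such that
\[
|\mathcal Q|\le\tfrac14D+C\sum_{j<J_0}\zeta_j^2,\qquad\zeta_j=\frac12\int\zeta P_j\,d\mu .
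\]
The identity $(2j+1)\sigma^2P_j=2jL_j+2(j+1)L_{j+1}$ and \eqref{Ak} give
\begin{equation}\label{zA}
(2j+1)\zeta_j=jA_j+(j+1)A_{j+1}+O_j(\nu).
\end{equation}
Therefore \eqref{Ddot} implies
\begin{equation}\label{Ddot2}
\frac{d\tilde D}{d\tau}\le-D+C_2\sum_{k\le J_0}A_k^2+C\eps^{3.1}.
\end{equation}

\medskip\noindent\textbf{Step 2: Equations for the moments.}
Take $\Phi=\beta\chi L_k$. Let $\mathfrak r$ denote quantities bounded by $C_k(o(1)\sqrt D+\eps^{1.6})$. The part of $\cS$ with $a\le\sigma\le2a$ has $m$-measure $O(\eps)$, and $L_k=O_k(a^2)$ there. So by \eqref{mudot}, the first integral on the right of \eqref{test} equals
\[
-\int(1-\mu^2)L_k'\,\sigma^{-2}\zeta\,d\mu+\mathfrak r .
\]
In the boundary term we use \eqref{hdot} with $\nb h$, together with the following consequence of \eqref{polar}:
\[
\Big[\frac{\rho^2}{p'}\vv[G_w]\cdot\nb h\Big]_{\rho=\rho_*}=-\frac d{d\mu}\Big((1-\mu^2)\rho_*^2\,G_w(\rho_*,\mu)\Big).
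\]
We integrate by parts and apply \eqref{Gw}. The errors, including those from replacing $\chi$ and $\rho_*$ by $1$, are of type $\mathfrak r$, because $\int\sigma^{-1}d\mu<\infty$ and $|G_w|\lessapprox\eps/\sigma$. This gives
\[
\frac{dA_k}{d\tau}=-\int(1-\mu^2)L_k'\,(1-K)(\sigma^{-2}\zeta)\,d\mu+\int L_k(\tilde\lambda-\tilde U\mu)\,d\mu+\mathfrak r .
\]
The operator $K$ is symmetric with respect to $(1-\mu^2)d\mu$. Moreover $(1-\mu^2)P_k'=\frac{k(k+1)}{2k+1}(P_{k-1}-P_{k+1})$, so that
\[
\tfrac12(1-\mu^2)(1-K)P_k'=c_k(L_k-L_{k+1}),\qquad c_k=\frac{k-2}2\Big(1-\frac1{(2k+1)^2}\Big).
\]
Here $c_1=-\frac49$, $c_2=0$, and $c_k-c_{k-1}\ge\frac13$ for $k\ge3$. Using \eqref{Ak} and \eqref{mod}, we obtain
\begin{align*}
\frac{dA_1}{d\tau}&=\tfrac49(A_1-A_2)+\tilde\lambda-\tfrac13\tilde U+\mathfrak r=-A_1+\mathfrak r,\\
\frac{dA_2}{d\tau}&=\tfrac49(A_1-A_2)-\tfrac13\tilde U+\mathfrak r=-A_2+\mathfrak r,\\
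\frac{dA_k}{d\tau}&=c_kA_{k+1}-c_{k-1}A_{k-1}-(c_k-c_{k-1})A_k+\mathfrak r\qquad(k\ge3).
\end{align*}

\medskip\noindent\textbf{Step 3: A Lyapunov functional.}
For $j\ge3$ the cross terms telescope, and
\[
\frac12\frac d{d\tau}\sum_{k\le j}A_k^2\le-\frac13\sum_{k\le j}A_k^2+c_jA_jA_{j+1}+\sum_{k\le j}|A_k\mathfrak r| .
\]
Since $4j(j+1)A_jA_{j+1}\le(jA_j+(j+1)A_{j+1})^2$, \eqref{zA} gives $c_jA_jA_{j+1}\le(2j+1)\zeta_j^2+C_j\nu$. By Parseval's identity, $\sum_j(2j+1)\zeta_j^2=\frac12\|\zeta\|_{L^2}^2\lesssim D$. We therefore average over the truncation level. For $J\ge J_0$, the quantity $\mathcal A=\frac1J\sum_{j=J}^{2J-1}\sum_{k\le j}A_k^2$ satisfies
\[
\frac{d\mathcal A}{d\tau}\le-\frac12\mathcal A+\Big(\frac CJ+C_J\,o(1)\Big)D+C_J\eps^{3.1}.
\]
Also $\mathcal A\ge\sum_{k\le J_0}A_k^2$, and the constant $C_2$ in \eqref{Ddot2} does not depend on $J$. Fix $J$ large, and then $R_0$ large. The functional $\mathcal H=\tilde D+4C_2\mathcal A$ then satisfies
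\[
\frac{d\mathcal H}{d\tau}\le-\frac14\mathcal H+C\eps^{3.1}.
\]
Initially $\mathcal H\lesssim\eps^4$. Since $|d\eps/d\tau|\lesssim\eps^2$, it follows that $\mathcal H\lesssim\eps^{3.1}$.
\end{proof}

\subsection{The wake}

\begin{proposition}\label{pB4}
We have $\cM\lesssim R_0^{-1}$.
\end{proposition}

\begin{proof}
Let $\Theta=r^{3n/2}z^2$. Let $u^{\rm w}$ be the velocity of $\omega^{\rm w}$, and let $u^{\rm h}=u-u^{\rm w}$, with potential $\varphi^{\rm h}$. By Lemma~\ref{moment} with $R_*=\infty$, the terms $\iint(u^{\rm w}\cdot\nb\Theta+\nu\mathcal L^*\Theta)\omega^{\rm w}$ contribute at most $C(\cM+Z)$ to $d\cM/dt$. The remaining terms involve either $u^{\rm h}$ or derivatives of the cutoff.

By \eqref{BS},
\[
|u^{\rm h}\cdot\nb\Theta|\lesssim\big(\varphi^{\rm h}+(r+z)|\nb\varphi^{\rm h}|\big)\Theta .
\]
The negligible vorticity contributes $O(\nu^2)$ to the bracket. The rest of $\omega-\omega^{\rm w}$ lies in $\mathcal N\cap\{x_1'\ge-\Lambda/2\}$. By \eqref{ker}, it contributes at most
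\[
C\,\frac{d\tau}{dt}\int_{\mathcal N\cap\{x_1'\ge-\Lambda/2\}}\frac{dx'}{|x-x'|^4}.
\]
This integral is $O(\Lambda^{-4})=O(\eps^{4/3})$ for $x_1\le-\Lambda$. It is $O(\eps^{2/5})=O(\Lambda^{-1})$ for $-\Lambda\le x_1\le-\Lambda/4$.

In the latter region the derivatives of the cutoff also produce a factor $O(\Lambda^{-1})\,d\tau/dt$, by Lemma~\ref{decomp}(c). There $\mathcal N$ is a tube of volume $O(\eps^2\Lambda)$. By \eqref{neg}, the integral of $\Theta\omega$ over this region is thus $O(\eps^2\Lambda R^{5n/2}\ell^5)=O(\eps^2\Lambda R^{5n/14})$. Altogether,
\[
\frac{d\cM}{dt}\le C(\cM+Z)+C\frac{d\tau}{dt}\big(\eps^{4/3}\cM+\eps^2R^{5n/14}\big).
\]
By \eqref{scales}, $\int\eps^{4/3}d\tau\lesssim1$ and $\int\eps^2R^{5n/14}d\tau\lesssim R_0^{-1}$. Also $\cM(0)+Z(0)\lesssim R_0^{-1}$ and $t\le1$. Gronwall's inequality completes the proof.
\end{proof}

\subsection{Closing the bootstrap}\label{sec44}

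\begin{proof}[Proof of Theorem~\ref{thm2}]
For small $\nu$, the conditions \eqref{visc} and (B1)--(B4) hold strictly at $t=0$. Let $[0,t_\nu]\subset[0,T_0]$ be the maximal interval on which they hold. By \eqref{mod},
\[
\frac d{d\tau}\log(\ell R^{3n/7})=-\lambda+\frac37\eps U=O(\eps^{3/2}),
\]
and $\int\eps^{3/2}d\tau=o(1)$ by \eqref{scales}. Thus $\ell R^{3n/7}=1+o(1)$. Together with Propositions~\ref{pB2}, \ref{pB3} and \ref{pB4}, this strictly improves (B1)--(B4).

Since $R'\approx R^{n/7}$, we have
\begin{equation}\label{remain}
t_\nu-t\lesssim R(t)^{1-n/7}\qquad(0\le t\le t_\nu),
\end{equation}
so $t_\nu\le T_0/2$ for large $R_0$. Condition \eqref{visc} keeps $R$ bounded, so the solution of \eqref{mod} continues past $t_\nu$. Hence equality holds in \eqref{visc} at $t=t_\nu$. Since $\cV\ell\approx R^{-2n/7}$, this means that
\begin{equation}\label{nuS}
\nu\approx S^{-11.3-21.7/n},\qquad\text{where }S=R(t_\nu)^{n/7}.
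\end{equation}
This is the stated size of $R(t_\nu)$. The bound on $\xi$ follows from (B2) and Lemma~\ref{exist}.
\end{proof}

\section{Dissipation of the kinetic energy}\label{sec5}

We keep the number $S$ from \eqref{nuS}. It tends to infinity as $\nu\to0$.

\begin{proposition}\label{diss}
For all sufficiently small $\nu$, we have $E(t_\nu+S^{-\alpha/2})\lesssim R_0^{-1}$.
\end{proposition}

\begin{proof}
Use the weight \eqref{ydef} with $R_*=S^{2/n}=R(t_\nu)^{2/7}$. At time $t_\nu$ the wake contributes at most $\cM$ to $\cY$, and the negligible vorticity contributes $O(\nu^2)$. The near vorticity contributes $O(y(R)R^{2n}\ell^5)=O((R_*/R)^\alpha)$, which tends to zero with $\nu$. Thus $\cY(t_\nu)\lesssim R_0^{-1}$. Lemma~\ref{moment}, \eqref{init} and Gronwall's inequality give
\begin{equation}\label{mor}
\cY\lesssim R_0^{-1}\quad\text{on }[t_\nu,T_0],\qquad\int_{t_\nu}^{T_0}\!\!\iint\frac yr\psi\omega\,dt\lesssim1 .
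\end{equation}

Let $R_2=S^{1-2\alpha}$. Write $E=\iint\psi\omega=E_1+E_2+E_3$, according to the regions $r\le R_*$, $R_*<r\le R_2$ and $r>R_2$. Note that $y\gtrsim Sr^{-\alpha}$ for $r\ge R_*$.

In the first region $f\lesssim1$ by \eqref{slow}. Hence $E_1\lesssim\cY+Z\lesssim R_0^{-1}$.

In the second region $y/r\gtrsim SR_2^{-1-\alpha}\ge S^\alpha$. So \eqref{mor} gives $\int_{t_\nu}^{T_0}E_2\,dt\lesssim S^{-\alpha}$.

In the third region, let $\delta^2=\nu S^{-\alpha}$. By \eqref{ker2},
\[
f(X)\lesssim\int_{|X-X'|<\delta}\frac{q\,dX'}{|X-X'|^3}+\delta^{-3}Z_r+r^{-3},\qquad Z_r\lesssim S^{-1}r^{\alpha-n}.
\]
We integrate this against $r^nz^2\omega=\Theta\omega/y$, and use Young's convolution inequality for the first term. This gives
\[
E_3\lesssim\delta^2\cE+\delta^{-3}S^{-2}R_2^{2\alpha-n}+S^{-1}.
\]
The energy identity gives $\int\delta^2\cE\,dt\lesssim S^{-\alpha}$. The second term determines our restriction on the dimension. Since $n\ge17$, \eqref{nuS} implies $\nu^{-3/2}\lesssim S^{18.87}$, and therefore
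\[
\delta^{-3}S^{-2}R_2^{2\alpha-n}\lesssim S^{18.87-19+38\alpha}\le S^{-\alpha}.
\]

Finally, $E$ is non-increasing. Averaging over $[t_\nu,t_\nu+S^{-\alpha/2}]\subset[0,T_0]$ yields
\[
E(t_\nu+S^{-\alpha/2})\lesssim R_0^{-1}+S^{-\alpha/2}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Existence on $[0,T_0]$ is Lemma~\ref{exist}. Since $E(0)\approx1$, we can fix $R_0$ so large that Proposition~\ref{diss} gives
\begin{equation}\label{loss}
E(t_\nu+S^{-\alpha/2})\le\delta_0E(0)\qquad\text{for all small }\nu .
\end{equation}
Let $u$ be the $H^\infty$ Euler solution with datum $u_0$, and let $T_*\in(0,\infty]$ be its lifespan. On compact subintervals of $[0,T_*)\cap[0,T_0]$, the $L^2$ estimate for the difference gives $\|u^\nu-u\|_{L^2}=O(\nu)$. Since $u$ conserves energy, this proves \eqref{before}. Together with \eqref{loss}, it also shows that
\[
T_*\le\liminf_{\nu\to0}t_\nu\le T_0/2 .
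\]

Suppose that $t_\nu\ge T_*+c_0$ along a sequence $\nu\to0$, for some $c_0>0$. By \eqref{remain}, the functions $R$ are then bounded on $[0,T_*]$ by a constant $\bar R$. Passing to the limit in (B2), we see that the Euler vorticity vanishes for $r>2\bar R$ and $t<T_*$. This vorticity is admissible, because $0\le\xi\le1$ and $\Gamma$ and $Z$ do not increase. By Lemma~\ref{vel}(a), the velocity is uniformly bounded on its support. The support therefore stays in a fixed ball, and $\omega\le r^nz$ is bounded on $[0,T_*)$. This contradicts the Beale--Kato--Majda criterion in $\R^d$ \cite{KP}, according to which a finite lifespan forces $\int_0^{T_*}\|\omega\|_{L^\infty}dt=\infty$.

Hence $t_\nu\to T_*$. Now \eqref{after} follows from \eqref{loss} and the energy identity.
\end{proof}

\end{document}
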